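\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Littlewood-type problems with two primes]
{Topological rigidity and Littlewood-type problems with two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ and $p$ be distinct primes. We show that for every pair of real
numbers $(u_1,u_2)$ the Littlewood constants of the pairs
$(\ell^ju_1,p^ku_2)$ have infimum zero, uniformly in $(u_1,u_2)$. We also prove,
with no exceptional set, a two-dimensional version of the $p$-adic problem of
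Einsiedler and Kleinbock in which each coordinate has its own prime. The main
tool is a Furstenberg-type theorem for solenoids over an arbitrary bounded
diagonal orbit. It assumes neither periodicity nor positive entropy.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{The conjectures and the main theorems}
Write $\langle z\rangle$ for the distance from $z\in\RR$ to $\ZZ$. By
Dirichlet's theorem the quantity
\[
 L(u_1,u_2)=\liminf_{q\to\infty}\,q\,\langle qu_1\rangle\langle qu_2\rangle
\]
is finite for all real $u_1,u_2$, and Littlewood conjectured that it is always
zero. De~Mathan and Teuli\'e \cite{MT} proposed the analogue
\begin{equation}\label{e:MT}
 \liminf_{q\to\infty}\,q\,|q|_p\,\langle qu\rangle=0\qquad(u\in\RR),
\end{equation}
where $p$ is a prime. Einsiedler and Kleinbock \cite{EK} asked the same
question about the more general product
\begin{equation}\label{e:EK}
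 |q|\cdot|qu-q_0|\cdot|qv-q_0|_p\qquad(u\in\RR,\ v\in\QQ_p).
\end{equation}
Measure rigidity shows that the exceptions to Littlewood's conjecture and to
\eqref{e:MT} form sets of Hausdorff dimension zero \cite{EKL,EK}.

This paper is about statements that hold for \emph{all} numbers. Throughout the
introduction $\ell$ and $p$ are distinct primes.

\begin{theorem}\label{t:main}
For every $\eps>0$ there is $N=N(\ell,p,\eps)$ with the following property. For
all $u_1,u_2\in\RR$ there are integers $0\le j,k\le N$ such that
\[
 L(\ell^ju_1,\,p^ku_2)\le\eps .
\]
\end{theorem}

The second theorem combines two products of the form \eqref{e:EK} with a common
denominator, just as Littlewood's product combines two instances of Dirichlet's
theorem. We put $|z|_+=\max(|z|,1)$.

\begin{theorem}\label{t:general}
For all $(u_1,v_1)\in\RR\times\QQ_\ell$ and $(u_2,v_2)\in\RR\times\QQ_p$,
\begin{equation}\label{e:general}
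 \liminf_{q\to\infty}\ \inf_{q_1,q_2\in\ZZ}\
 q\cdot|qu_1-q_1|_+\,|qv_1-q_1|_\ell\cdot|qu_2-q_2|_+\,|qv_2-q_2|_p=0 .
\end{equation}
\end{theorem}

The use of $|\cdot|_+$ makes the statement stronger, and keeps it meaningful
when $u_1$ or $u_2$ is rational. For $u_1=u_2=0$ it says that any $\ell$-adic
number and any $p$-adic number have simultaneous approximations $q_1/q$, $q_2/q$
for which $q\,|q_1|_+|q_2|_+\,|qv_1-q_1|_\ell\,|qv_2-q_2|_p$ is arbitrarily small.

There is also a version for linear forms. For $x\in\ZZ\smallsetminus\{0\}$ let
$H_p(x)=|x|\,|x|_p$, and let $H_p(0)=1$.

\begin{theorem}\label{t:linear}
For all $u_1,u_2\in\RR$,
\[
 \inf_{(x,y)\in\ZZ^2\smallsetminus\{0\}}H_\ell(x)\,H_p(y)\,\langle xu_1+yu_2\rangle=0 .
\]
\end{theorem}

Without the factors $|x|_\ell$ and $|y|_p$ this would be the dual form of
Littlewood's conjecture \cite{CSD}. With the restriction $x=0$ it would be
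\eqref{e:MT}.

These results fall short of both conjectures, which remain open. In particular,
one has $L(u_1,u_2)\le(\ell^jp^k)^2L(\ell^ju_1,p^ku_2)$, but the exponents in
Theorem~\ref{t:main} depend on $\eps$, so one cannot conclude that
$L(u_1,u_2)=0$.

\subsection{Relation to earlier work}
The closest result is \cite[Thm.~1.3]{EK}, which states that
$\liminf q\,|q|_\ell|q|_p\langle qu\rangle=0$ for every real $u$. A rate was
obtained in \cite{BLMV}, and Harrap and Haynes \cite{HH} replaced one of the
two norms by a pseudo-absolute value. In these theorems both families of
multipliers act on the same number, so the problem takes place on the circle, as
in Furstenberg's theorem \cite{F}. Einsiedler, Fishman and Shapira \cite{EFS}
proved that $\inf_n\liminf_q q\langle qnu\rangle=0$ for every $u$, where $n$ runs
through all positive integers.

In our theorems each number is multiplied by the powers of one prime only.
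Such orbits on the circle can have many different closures, and Furstenberg's
theorem does not apply. Instead, a counterexample would give a point of
\[
 \bigl(\SL(2,\RR)\times\SL(2,\QQ_\ell)\bigr)/\SL\bigl(2,\ZZ[\tfrac1\ell]\bigr)
\]
with bounded diagonal orbit, coming from $u_1$, together with an invariant
family of translated lattices over this orbit, coming from $u_2$. Over a
\emph{periodic} orbit such families are governed by Berend's theorem \cite{Be}.
Rigidity over periodic orbits underlies Shapira's solution of Cassels' problem
\cite{S} and its recent $p$-adic version by Aka, Gorodnik, Vishe and Yifrach
\cite{AGVY}. Here we know nothing about the base orbit except that it is
bounded, and the point of this paper is that this is enough.

\subsection{Method of proof}
The argument has three steps.
\begin{enumerate}
\item[(i)] By compactness and duality, it suffices to show that every nonempty
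closed invariant subset of a certain bundle of solenoids contains a torsion
point (Theorem~\ref{t:rigidity}).
\item[(ii)] An invariant set without torsion points contains two points of one
fibre whose difference is nonzero and purely $\ell$-adic. Multiplication by $p$
does not move the base point, and it spreads this difference over an
$\ell$-adic ball. The diagonal action then spreads the ball over a whole fibre.
\item[(iii)] By applying (ii) repeatedly we find arbitrarily long progressions
with torsion difference in the invariant set, and this leads to a contradiction.
\end{enumerate}
The passage through difference sets is due to Furstenberg \cite{F}, and
step~(iii) adapts the proof of his theorem given by Boshernitzan \cite{Bo}. The
use of a unit of infinite order acting isometrically on a $p$-adic coordinate
goes back, in this subject, to \cite{MT}; see also \cite{BBEK}. What removes
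the need for periodicity is that in step~(ii) both the recurrence and the
isometry come from a scalar.

Step~(i) is carried out in \S\ref{s:dynamics}, and steps (ii) and~(iii) in
\S\ref{s:rigidity}. In \S\ref{s:conclusion} we deduce the three theorems and
extend two of them to composite bases and pseudo-absolute values. The only
outside results used are Mahler's criterion, Minkowski's convex body theorem and
Birkhoff's recurrence theorem.

\section{A dynamical reformulation}\label{s:dynamics}

\subsection{Chains of lattices and Mahler's criterion}\label{s:chains}
Fix integers $b,R\ge2$. For the theorems above one takes $b=p$ and $R=\ell$. We
write $\|\cdot\|$ for the supremum norm on $\RR^2$ and $|\Lambda|$ for the
covolume of a lattice $\Lambda\subset\RR^2$, and we put
\[
 a_t=\begin{pmatrix}e^{-t}&\\&e^t\end{pmatrix}\qquad(t\in\RR).
\]
By Minkowski's theorem $\Lambda$ has a nonzero vector of norm at most
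$|\Lambda|^{1/2}$.

A \emph{chain} is a finite or infinite sequence of lattices
$\Lambda_0\supset\Lambda_1\supset\cdots$ in $\RR^2$ such that every index
$[\Lambda_j:\Lambda_{j+1}]$ lies in $[2,R]$ and is coprime to $b$, and every
quotient $\Lambda_0/\Lambda_j$ is cyclic. For $\delta>0$ let $X_\delta$ be the
set of infinite chains $\Lambda=(\Lambda_j)_{j\ge0}$ with $|\Lambda_0|=1$ and
\begin{equation}\label{e:bounded}
 \|a_t\lambda\|\ge\delta\,|\Lambda_j|^{1/2}\quad\text{for all }
 j\ge0,\ t\in\RR,\ \lambda\in\Lambda_j\smallsetminus\{0\}.
\end{equation}
To $\Lambda\in X_\delta$ we attach the compact abelian groups
\[
 G_\Lambda=\varprojlim_j\RR^2/\Lambda_j,\qquad
 K_\Lambda=\varprojlim_j\Lambda_0/\Lambda_j=\{\xi\in G_\Lambda:\xi_0=0\}.
\]
Thus a point $\xi\in G_\Lambda$ is a nested sequence of cosets
$\xi_0\supset\xi_1\supset\cdots$, with $\xi_j\in\RR^2/\Lambda_j$. Multiples of
cosets are always taken in the quotient group. By \eqref{e:bounded} we have
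$\bigcap_j\Lambda_j=\{0\}$, so the natural homomorphism $\RR^2\to G_\Lambda$ is
injective. We use it to regard vectors as elements of $G_\Lambda$.

Let
\[
 Y_\delta=\{(\Lambda,\xi):\Lambda\in X_\delta,\ \xi\in G_\Lambda\},
\]
with the topology of convergence of each $\Lambda_j$ and each $\xi_j$. This is a
compact metrizable space. Indeed, by Mahler's criterion any sequence has a
subsequence along which $\Lambda_0^{(n)}=g_n\Lambda_0$ with $g_n\to\mathrm{Id}$
in $\GL(2,\RR)$. The lattice $\Lambda_0$ has finitely many sublattices of index
at most $R^j$. So by a diagonal argument we may assume that, for each $j$, the
lattice $g_n^{-1}\Lambda_j^{(n)}$ is eventually constant and the cosets
$\xi_j^{(n)}$ converge. Condition \eqref{e:bounded} passes to the limit.

There are three commuting continuous operations on $Y_\delta$:
\begin{align*}
 a_t(\Lambda,\xi)&=(a_t\Lambda_j,\,a_t\xi_j)_{j\ge0},\\
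 \sigma(\Lambda,\xi)&=\bigl(|\Lambda_1|^{-1/2}\Lambda_{j+1},\,
                           |\Lambda_1|^{-1/2}\xi_{j+1}\bigr)_{j\ge0},\\
 b\cdot(\Lambda,\xi)&=(\Lambda,b\xi).
\end{align*}
The first two map each fibre $G_\Lambda$ isomorphically onto another fibre. We
call a subset of $Y_\delta$ \emph{invariant} if it is mapped into itself by all
$a_t$, by $\sigma$ and by $b$. A point $(\Lambda,\xi)$ is a \emph{torsion point}
if $\xi$ has finite order.

\begin{theorem}\label{t:rigidity}
Every nonempty closed invariant subset of $Y_\delta$ contains a torsion point.
\end{theorem}

The proof is given in \S\ref{s:rigidity}. In the rest of this section we turn
the theorem into a statement about finite chains.

\subsection{Invariant sets and short vectors}

\begin{proposition}\label{p:grid}
Let $\eps_0,\eps_1,\dots$ be positive numbers. There is $N\ge1$ with the
following property. For every chain $\Lambda_0\supset\dots\supset\Lambda_N$ and
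every $\theta\in\RR^2$ there are integers $0\le j,k,m\le N$, a real number
$|t|\le N$ and a vector $\zeta\in mb^k\theta+\Lambda_j$, nonzero if $m=0$, such
that
\begin{equation}\label{e:short}
 \|a_t\zeta\|<\eps_m|\Lambda_j|^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that for each $N$ there is a counterexample
$(\Lambda_j^{(N)})_{j\le N}$, $\theta_N$. After rescaling we may assume that
$|\Lambda_0^{(N)}|=1$. The lattice $\Lambda_0^{(N)}$ has no nonzero vector
shorter than $\eps_0$. So, as in \S\ref{s:chains}, there is a subsequence along
which $\Lambda_j^{(N)}\to\Lambda_j$ and $\theta_N+\Lambda_j^{(N)}\to\xi_j$ for
every $j$.

The failure of \eqref{e:short} for $m=0$ shows that $\Lambda\in X_{\eps_0}$. Its
failure for $m\ge1$ shows that
\begin{equation}\label{e:Z}
 \|a_t\zeta\|\ge\eps_m|\Lambda_j|^{1/2}\quad\text{for all }
 m\ge1,\ j,k\ge0,\ t\in\RR,\ \zeta\in mb^k\xi_j .
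\end{equation}
Hence the set of points of $Y_{\eps_0}$ satisfying \eqref{e:Z} is nonempty. It
is closed and invariant. It contains no torsion point, because $m\xi=0$ would
allow $\zeta=0$ in \eqref{e:Z}. This contradicts Theorem~\ref{t:rigidity}.
\end{proof}

\subsection{The dual statement}

\begin{proposition}\label{p:dual}
For every $0<\eps<1$ there is $N\ge1$ with the following property. Let
$\Delta_0\subset\dots\subset\Delta_N$ be lattices in $\RR^2$ such that
$\Delta_N/\Delta_0$ is cyclic and every index $[\Delta_{j+1}:\Delta_j]$ lies in
$[2,R]$ and is coprime to $b$. Let $\theta\in\RR^2$. Then there are
$0\le j,k\le N$, $|t|\le N$ and $x\in\Delta_j\smallsetminus\{0\}$ such that
\begin{equation}\label{e:dual}
 \|a_tx\|^2\cdot\max\Bigl(\langle b^k\,x\cdot\theta\rangle,\ \frac{\eps}{N^2}\Bigr)
 \le\eps\,|\Delta_j| .
\end{equation}
In particular $\|a_tx\|\le N|\Delta_j|^{1/2}$.
\end{proposition}

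\begin{proof}
The dual lattices $\Lambda_j=\Delta_j^*$ form a chain, and
$|\Lambda_j|=|\Delta_j|^{-1}$. Apply Proposition~\ref{p:grid} with
$\eps_0=\eps^{1/2}$ and $\eps_m=\eps/(2m^2)$ for $m\ge1$. We obtain $j,k,m,t$ and
$\zeta=(\zeta_1,\zeta_2)$, and we prove \eqref{e:dual} with $-t$ in place of $t$.

If $m=0$, then $x=|\Delta_j|\,(\zeta_2,-\zeta_1)$ is a nonzero vector of
$\Delta_j$, and
\[
 \|a_{-t}x\|=|\Delta_j|\,\|a_t\zeta\|<(\eps|\Delta_j|)^{1/2}.
\]
This is enough, since the maximum in \eqref{e:dual} is at most $1$.

If $m\ge1$, choose a nonzero $x'\in\Delta_j$ with
$\|a_{-t}x'\|\le|\Delta_j|^{1/2}$, and put $x=mx'$. Then
$b^kx\cdot\theta\equiv x'\cdot\zeta\pmod1$, and
\[
 |x'\cdot\zeta|\le2\,\|a_{-t}x'\|\,\|a_t\zeta\|\le\eps/m^2 .
\]
As $m\le N$, the maximum in \eqref{e:dual} is at most $\eps/m^2$, while
$\|a_{-t}x\|^2\le m^2|\Delta_j|$.
\end{proof}

\section{Topological rigidity on $Y_\delta$}\label{s:rigidity}

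We shall need to keep track of an auxiliary point of the solenoid, so we work in
the compact space
\[
 \widetilde Y=\{(\Lambda,\tau,\xi):\Lambda\in X_\delta,\ \tau,\xi\in G_\Lambda\}.
\]
The maps $a_t$ and $\sigma$ act on all three entries. A \emph{fibre} of
$\widetilde Y$ is a set $\{(\Lambda,\tau)\}\times G_\Lambda$. We identify
$Y_\delta$ with the subset $\tau=0$.

\subsection{Large cosets}

\begin{lemma}\label{l:cosets}
Let $E\subset\widetilde Y$ be closed and invariant under all $a_t$. Suppose that
for every $n$ the set $E$ contains, in some fibre, a coset of a subgroup
$J\subset G_\Lambda$ whose image in $\RR^2/\Lambda_0$ is finite of order at least
$n$. Then $E$ contains a whole fibre.
\end{lemma}

\begin{proof}
We first show that if a lattice $\Delta$ has no nonzero vector on a coordinate
axis, then for some $t$ every point of $\RR^2$ is within $|\Delta|^{1/2}$ of
$a_t\Delta$. For each pair $\pm\lambda$ of primitive vectors of $\Delta$,
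consider the set of $t$ for which $a_t\lambda$ is a shortest nonzero vector of
$a_t\Delta$. This set is closed, and it is bounded because
$\|a_t\lambda\|\to\infty$ as $t\to\pm\infty$. These sets form a locally finite
cover of the connected space $\RR$, so two of them meet. At a common point $t$,
the lattice $a_t\Delta$ has two independent vectors of norm at most
$|\Delta|^{1/2}$. This gives the claim.

Now fix $i\ge1$, and take a coset $C$ of a subgroup $J$ as in the hypothesis,
with $n=i^2R^i$. The image of $J$ in $\RR^2/\Lambda_i$ is finite of order at
least $n$. So it equals $\Delta/\Lambda_i$ for a lattice $\Delta$ with
$|\Delta|\le R^i/n=i^{-2}$. By \eqref{e:bounded}, $\Lambda_i$ has no nonzero
vector on an axis, and hence neither has $\Delta$. Choose $t$ as above. Then
$a_tC$ is a subset of $E$, lying over some base point
$(\Lambda^{(i)},\tau^{(i)})$, and the union of the $i$-th coordinates of its
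elements is $(1/i)$-dense in $\RR^2$.

Pass to a subsequence along which $(\Lambda^{(i)},\tau^{(i)})$ converges to some
$(\Lambda,\tau)$. Let $\xi\in G_\Lambda$, $j\ge0$ and $z\in\xi_j$. For $i\ge j$
there is a point of $E$ over $(\Lambda^{(i)},\tau^{(i)})$ whose $i$-th
coordinate, and hence whose $j$-th coordinate, contains a vector within $1/i$ of
$z$. Any limit of these points lies in $E$ over $(\Lambda,\tau)$ and agrees with
$\xi$ in the coordinates $0,\dots,j$. Letting $j\to\infty$ gives
$(\Lambda,\tau,\xi)\in E$.
\end{proof}

\subsection{Differences within a fibre}

\begin{lemma}\label{l:differences}
Let $B>1$ be a power of $b$. Let $W\subset\widetilde Y$ be nonempty, closed, and
mapped into itself by all $a_t$, by $\sigma$ and by
$(\Lambda,\tau,\xi)\mapsto(\Lambda,\tau,B\xi)$. Suppose that $\xi$ has infinite
order for every $(\Lambda,\tau,\xi)\in W$. Then the set
\[
 E=\{(\Lambda,\tau,\xi'-\xi):\ (\Lambda,\tau,\xi),\,(\Lambda,\tau,\xi')\in W\}
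\]
contains a whole fibre.
\end{lemma}

\begin{proof}
The sequences of indices $([\Lambda_j:\Lambda_{j+1}])_{j\ge0}$ of points of $W$
form a nonempty closed shift-invariant subset of $\{2,\dots,R\}^{\NN}$. Choose a
minimal subset of it, and keep only the points of $W$ whose sequence lies in this
subset. The hypotheses still hold. By minimality there is a finite set $S$ of
primes, none dividing $b$, such that in each remaining chain every prime in $S$
divides infinitely many indices and no other prime divides any. The groups
$\Lambda_0/\Lambda_j$ are cyclic, so for all these chains
\begin{equation}\label{e:K}
 K_\Lambda\cong\ZZ_S:=\prod_{\ell\in S}\ZZ_\ell .
\end{equation}
Note also that $E$ is compact and is preserved by the same maps as $W$.

\smallskip
\emph{Step 1: $E$ contains a point $(\Lambda,\tau,h)$ with
$h\in K_\Lambda\smallsetminus\{0\}$.}
Fix a fibre that meets $W$, over a chain $\Lambda$. Multiplication by $B$ is a
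continuous self-map of the compact intersection, so it has a recurrent point
$\xi$ there. Thus there are $k_n\to\infty$ with
\[
 \eta_n=(B^{k_n}-1)\xi\longrightarrow0 ,
\]
and each $\eta_n$ gives a point of $E$. Write $\eta_n=w_n+h_n$, where
$w_n\in\RR^2$, $\|w_n\|\to0$ and $h_n\in K_\Lambda$.

Suppose that $h_n=0$ for infinitely many $n$. For any two such indices $n,n'$ we
have
\[
 (B^{k_{n'}}-1)\,w_n=(B^{k_n}-1)\,w_{n'}
\]
in $G_\Lambda$, and hence in $\RR^2$. Letting $n'\to\infty$ gives $w_n=0$. Then
$\eta_n=0$ and $\xi$ has finite order, which is excluded. So $h_n\ne0$ for all
large $n$.

Let $j_n\ge0$ be the largest $j$ for which the $j$-th coordinate of $h_n$ is
zero. Then
\[
 \sigma^{j_n}\eta_n=|\Lambda_{j_n}|^{-1/2}w_n+h_n',
\]
where the coordinate of index $0$ of $h_n'=\sigma^{j_n}h_n$ is zero and the
coordinate of index $1$ is not. The latter coset consists of nonzero vectors of
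the lattice $(\sigma^{j_n}\Lambda)_0$, so all its elements have norm at least
$\delta$. The vectors $|\Lambda_{j_n}|^{-1/2}w_n$ tend to $0$. Therefore any limit
$(\Lambda',\tau',h)$ of these points of $E$ has $h_0=0$ and $h_1\ne0$, as
required. We rename it $(\Lambda,\tau,h)$.

\smallskip
\emph{Step 2: $E$ contains a coset of an infinite subgroup of $K_\Lambda$.}
Choose $e\ge1$ such that $M=B^e-1$ is divisible by $\ell^2$ for every
$\ell\in S$. The positive powers of $1+M$ are dense in the multiplicative group
$1+M\ZZ_\ell$ for each $\ell\in S$. These are pro-$\ell$ groups for distinct
primes, so the powers are dense in their product $1+M\ZZ_S$. Multiplication by
$B$ preserves $E$ and fixes $(\Lambda,\tau)$. Hence $E$ contains, over
$(\Lambda,\tau)$, the coset
\[
 h+J,\qquad J=M\ZZ_S\,h\subset K_\Lambda .
\]
By \eqref{e:K} the group $K_\Lambda$ is torsion-free, so $J$ is infinite.

\smallskip
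\emph{Step 3.} The image of $J$ in $\Lambda_0/\Lambda_j$ is finite, and its order
tends to infinity with $j$. This image is isomorphic to the image of $\sigma^jJ$
in $\RR^2/(\sigma^j\Lambda)_0$. Since $E$ contains the cosets $\sigma^j(h+J)$,
Lemma~\ref{l:cosets} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{t:rigidity}}
Suppose that $Z\subset Y_\delta$ is nonempty, closed and invariant, and has no
torsion point. Let $q>\max(b,R)$ be a prime, and let $B=b^{q-1}$. For $n\ge0$ put
\[
 W_n=\bigl\{(\Lambda,\tau,\xi):\ q\tau=0,\ \ \tau_0\ne0,\ \
 (\Lambda,\xi+i\tau)\in Z\text{ for }0\le i\le n\bigr\}.
\]
If $q\tau=0$ and $\tau_0\ne0$, then every vector of $\tau_0$ has norm at least
$\delta/q$. Hence $W_n$ is closed. It is preserved by $a_t$, and by $\sigma$
because $\tau_0\ne0$ implies $\tau_1\ne0$. It is preserved by $\xi\mapsto B\xi$
because $B\tau=\tau$.

We show by induction that $W_n$ is nonempty. The kernel of
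$\RR^2/\Lambda_{j+1}\to\RR^2/\Lambda_j$ has order coprime to $q$, so this map is
bijective on $q$-torsion. Thus every $G_\Lambda$ contains a point $\tau$ with
$q\tau=0$ and $\tau_0\neq0$, and $W_0$ is nonempty. If $W_n$ is nonempty, then it
satisfies the hypotheses of Lemma~\ref{l:differences}. So over some
$(\Lambda,\tau)$ every element of $G_\Lambda$ is a difference of two points of
$W_n$. In particular $\tau$ is such a difference: for some $\xi$, both
$(\Lambda,\tau,\xi)$ and $(\Lambda,\tau,\xi+\tau)$ lie in $W_n$. Then
$(\Lambda,\tau,\xi)\in W_{n+1}$.

Taking $n=q-1$, we see that $Z$ contains a coset of a subgroup whose image in
$\RR^2/\Lambda_0$ has order $q$. This holds for all large primes $q$. By
Lemma~\ref{l:cosets}, $Z$ contains a whole fibre, and with it a torsion point
$(\Lambda,0)$. This is a contradiction. \qed

\section{Conclusion}\label{s:conclusion}

In \S\S\ref{s:pf1}--\ref{s:pf3} we take $b=p$, $R=\ell$ and $r_j=\ell^j$, and
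we fix $0<\eps<1$.

\subsection{Proof of Theorem~\ref{t:main}}\label{s:pf1}
Let $N$ be given by Proposition~\ref{p:dual}. If $u_1$ is rational, then
$L(u_1,u_2)=0$, so we assume that $u_1$ is irrational. For $s>0$ apply the
proposition to
\[
 \Delta_j=a_s\{(q,\,qu_1-z/r_j):q,z\in\ZZ\},\qquad\theta=a_{-s}(u_2,0).
\]
Here $|\Delta_j|=1/r_j$, and a vector $x=a_s(q,qu_1-z/r_j)$ has
$x\cdot\theta=qu_2$. The product of the two coordinates of $x$ is at most
$\|a_tx\|^2$ in absolute value. So we obtain $j,k\le N$ and $(q,z)\ne(0,0)$ with
\[
 |q|\cdot|qr_ju_1-z|\cdot\langle qb^ku_2\rangle\le\eps,\qquad
 |qr_ju_1-z|\le NR^{N}e^{N-s}.
\]
Let $s\to\infty$ along a sequence on which $(j,k)$ is constant. Since $u_1$ is
irrational, the second inequality forces $|q|\to\infty$. The first then gives
$L(r_ju_1,b^ku_2)\le\eps$. \qed

\subsection{Proof of Theorem~\ref{t:general}}\label{s:pf2}
Multiplying $(q,q_1,q_2)$ by a positive integer $n$ multiplies the product in
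\eqref{e:general} by at most $n^3$. So it is enough to make the product
arbitrarily small for some $q\ge1$. Restricting $q$ to the multiples of a fixed
power of $\ell p$, we may also assume that $v_1\in\ZZ_\ell$ and $v_2\in\ZZ_p$.

Let $N$ be given by Proposition~\ref{p:dual}, and let $T$ be an integer that is
large in terms of $N$ and $\eps$. Choose an integer $c\equiv v_2\pmod{p^T}$.
Apply the proposition to
\begin{gather*}
 \Delta_j=\{(q,\,qu_1-q_1):\ q,q_1\in\ZZ,\ \ |qv_1-q_1|_\ell\le\ell^{\,j-T}\},\\
 \theta=\bigl(p^{-T}(u_2-c),\,0\bigr).
\end{gather*}
Here $|\Delta_j|=\ell^{\,T-j}$, and $\Delta_N/\Delta_0$ is cyclic of order
$\ell^N$. We obtain $j,k,t$ and $x=(q,qu_1-q_1)$. Let $\rho$ be the maximum that
appears in \eqref{e:dual}, and put $A=(\eps\ell^{\,T-j}/\rho)^{1/2}$. Then
\[
 |q|\le e^tA,\qquad|qu_1-q_1|\le e^{-t}A,\qquad
 \eps\,\ell^{\,T-j}\le A^2\le N^2\ell^{\,T-j}.
\]
For large $T$ we have $1\le e^{\pm t}A<\ell^{\,T-j}$. If $q$ were zero, $q_1$
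would be a nonzero multiple of $\ell^{\,T-j}$, which is now impossible. So,
changing the sign of $x$ if necessary, $q\ge1$ and
\begin{equation}\label{e:first}
 q\cdot|qu_1-q_1|_+\,|qv_1-q_1|_\ell\le A^2\ell^{\,j-T}=\eps/\rho .
\end{equation}

Let $z$ be an integer nearest to $p^kx\cdot\theta=qp^{k-T}(u_2-c)$, and put
$q_2=qc+zp^{T-k}$. Then
\[
 |qu_2-q_2|=p^{T-k}\langle p^kx\cdot\theta\rangle,\qquad|qv_2-q_2|_p\le p^{k-T}.
\]
For large $T$ we have $p^{k-T}\le\eps/N^2$, and hence
$|qu_2-q_2|_+\,|qv_2-q_2|_p\le\rho$. Together with \eqref{e:first}, this bounds
the product in \eqref{e:general} by $\eps$. \qed

\subsection{Proof of Theorem~\ref{t:linear}}\label{s:pf3}
Let $N$ be given by Proposition~\ref{p:grid} for $\eps_m=(\eps/|m|_+)^{1/2}$.
For large $s$ apply the proposition to
\[
 \Lambda_j=a_s\{(x,\,xu_1-z):x\in r_j\ZZ,\ z\in\ZZ\},\qquad\theta=a_s(0,u_2).
\]
Here $|\Lambda_j|=r_j$. With $y=mb^k$ we obtain $x\in r_j\ZZ$ and $z\in\ZZ$ such
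that $(x,y,z)\ne0$ and
\[
 \frac{|x|}{r_j}\,|m|_+\,|xu_1+yu_2-z|<\eps,\qquad
 |xu_1+yu_2-z|\le R^Ne^{N-s}<\frac{\eps}{N}.
\]
The second inequality shows that $(x,y)\ne0$. We have $H_p(y)\le|m|_+\le N$. If
$x\ne0$, then $H_\ell(x)\le|x|/r_j$, and we use the first inequality. If $x=0$,
we use the second. In both cases
$H_\ell(x)H_p(y)\langle xu_1+yu_2\rangle<\eps$. \qed

\subsection{Pseudo-absolute values}
Let $\cD=(r_j)_{j\ge0}$ be an increasing sequence of integers with $r_0=1$ and
$r_j\mid r_{j+1}$. As in \cite{MT}, put $|x|_\cD=\inf\{1/r_j:r_j\mid x\}$. Let
$H_\cD(x)=|x|\,|x|_\cD$ for $x\ne0$ and $H_\cD(0)=1$, and write $H_b$ when
$\cD=(b^j)$.

\begin{theorem}
Suppose that the ratios $r_{j+1}/r_j$ are at most $R$ and are coprime to an
integer $b\ge2$. For every $\eps>0$ there is $N=N(R,b,\eps)$ such that
\[
 \min_{0\le j,k\le N}L(r_ju_1,\,b^ku_2)\le\eps\qquad\text{for all }u_1,u_2\in\RR .
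\]
Moreover $\inf_{(x,y)\ne0}H_\cD(x)H_b(y)\langle xu_1+yu_2\rangle=0$ for all
$u_1,u_2\in\RR$.
\end{theorem}

\begin{proof}
The arguments of \S\ref{s:pf1} and \S\ref{s:pf3} use only these properties of
$r_j$ and $b$.
\end{proof}

\subsection{Questions}
Coprimality is essential in Step~2 of Lemma~\ref{l:differences}, where the
scalar must act on $K_\Lambda$ as a unit. Our proof therefore says nothing about
the case $\ell=p$, although Littlewood's conjecture predicts
Theorem~\ref{t:main} in that case too. It would also be interesting to have an
explicit bound for $N(\ell,p,\eps)$, in the spirit of \cite{BLMV}.

\end{document}
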